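# Model Averaging for Density Estimation with Optimal Oracle Constants

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given $S$ candidate densities and $n$ observations from an arbitrary distribution, we seek an estimator whose loss is at most a constant times that of the best candidate, plus a small remainder. We average the candidates and learn the weights from held-out observations. For total variation, we attain the optimal constant $2$ with the optimal remainder $\sqrt{\log(S/\delta)/n}$ at confidence $1-\delta$, in $O(nS)$ time on any sample space. Earlier estimators with constant $2$ lost at least logarithmic factors in the sample size, and their running time grew with the size of the sample space. For the Hellinger distance, we prove that the optimal constant is $\sqrt2$. More generally, it is $1/\alpha$ for the power divergence of order $\alpha\in(0,1)$, and we find the sharp trade-off between this constant and the remainder.

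**Index Terms:** Density estimation, Hellinger distance, Hypothesis selection, Model averaging, Oracle inequality, Total variation

## I. Introduction

A density estimate is often chosen from a list, such as kernel estimates with different bandwidths or mixtures with different numbers of components. Usually every member of the list is wrong. A procedure is then judged by an oracle inequality, which bounds its loss by a multiple of the smallest loss in the list plus a remainder. The multiple matters because its effect does not vanish as the sample grows.

There are two classical approaches. The first uses total variation and is also known as hypothesis selection. The minimum distance estimate of Yatracos (1985), developed by Devroye and Lugosi (2001), has constant $3$ and needs $O\{\log(S/\delta)/\varepsilon^2\}$ observations for a remainder $\varepsilon$. Chan et al. (2014) showed that no estimator has a constant below $2$. Bousquet, Kane and Moran (2019) showed that selection cannot improve on $3$, whereas an estimator allowed to leave the list attains $2$ with a sample size polynomial in $S$. Bousquet et al. (2021) reduced this sample size to the optimal one up to polylogarithmic factors. As Aamand et al. (2025) emphasize, that algorithm takes time polynomial in the cardinality of the sample space, and so does not run on real-valued data. They also proved that mixtures of the candidates cannot improve on $3-2/S$.

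The second approach uses the Hellinger distance. It rests on the robust tests of Le Cam and Birgé, and includes T-estimators (Birgé, 2006) and $\rho$-estimators (Baraud, Birgé and Sart, 2017). These have a remainder of order $\log(S/\delta)/n$ for the squared distance, with larger leading constants. Already for two candidates, the test of Baraud (2011) gives the factor $3+2\sqrt2$ for the squared distance. Suresh (2021) and Modak (2025) study the constants attainable by tests.

To our knowledge, two questions have remained open. Can the constant $2$ in total variation be attained with the optimal sample size, and by an efficient algorithm? What is the best constant for the Hellinger distance?

We answer both by an averaging method that resembles that of Yan, Zhang and Zhao (2023). For regression with distribution-valued responses, they average the candidates in coordinates where the loss is convex, so that the result is a weighted Fréchet mean of the candidates. They choose the weights by validating this average on held-out data. Their held-out Wasserstein loss is observable, but our losses are not. We therefore bound the excess loss of the current average by a linear functional of the unknown distribution, which one fresh observation can estimate. We update the weights with that observation and finally average all the fits.

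Section II describes the procedures and Section III states their properties. Section IV compares them with earlier methods, Section V gives applications, and Section VI concludes. The proofs are in the Appendix.

## II. An averaging strategy for density estimation

### A. Preliminaries

Let $f_1,\ldots,f_S$, with $S\ge2$, be finite-valued probability densities with respect to a $\sigma$-finite measure $\mu$. We identify a density with its distribution, and integrals are taken with respect to $\mu$. For a probability measure $P$, write $P\varphi$ for the mean of $\varphi$ under $P$, and let $p$ be the density of the absolutely continuous part of $P$. Our losses are
$$
d_{TV}(P,f)=\sup_{0\le\varphi\le1}\Big|P\varphi-\int\varphi f\Big|,
\qquad
D_\alpha(P,f)=1-\int p^\alpha f^{1-\alpha},\quad 0<\alpha<1 .
$$
The Hellinger distance is $h=D_{1/2}^{1/2}$. Both $d_{TV}$ and $D_\alpha$ are convex in $f$. For two densities, $d_{TV}(f,g)=\int(f-g)_+$.

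**Definition 1.** An estimator $\hat f$ has *oracle constant* $c$ and *remainder* $\varepsilon$ for a loss $d$, at confidence $1-\delta$, if for every $P$, with probability at least $1-\delta$,
$$
d(P,\hat f)\le c\min_s d(P,f_s)+\varepsilon .
$$

### B. Candidates and weighted averages

Let $\mathcal W=\{\mathbf w\in(0,1]^S:\sum_sw_s=1\}$. For $\mathbf w\in\mathcal W$ and $\tau\in(0,1]$, define the mixture and the pointwise weighted quantile
$$
m_{\mathbf w}(x)=\sum_sw_sf_s(x),\qquad
Q_{\mathbf w,\tau}(x)=\min\Big\{y\ge0:\sum_sw_s\mathbf 1\{f_s(x)>y\}\le\tau\Big\}.
$$
The function $Q=Q_{\mathbf w,\tau}$ minimizes $\sum_sw_s\int(f_s-g)_++\tau\int g$ over $g\ge0$. When it integrates to one, it is thus a weighted Fréchet median of the candidates in total variation. The level $\tau$ is a Lagrange multiplier for the total mass, and we shall learn it along with the weights.

By the definition of $Q$,
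$$
\sum_sw_s\mathbf 1\{f_s>Q\}\le\tau\le\sum_sw_s\mathbf 1\{f_s\ge Q\}.
$$
Set $\varphi_s(x)=1$ if $f_s(x)>Q(x)$ and $\varphi_s(x)=0$ if $f_s(x)<Q(x)$. Give the tied candidates a common value in $[0,1]$, chosen so that the weighted sum of the $\varphi_s(x)$ is $\tau$. Then, at every point,
$$
\sum_sw_s\varphi_s=\tau,\qquad (f_s-Q)_+=\varphi_s(f_s-Q),\qquad \tau Q\le m_{\mathbf w}. \tag{1}
$$
The last relation follows by averaging the inequalities $\varphi_sQ\le f_s$.

### C. Weight choice

Each average is validated on an observation that it has not yet used.

**Procedure A (total variation).** Fix $\delta\in(0,1)$ and put $\eta=\{\log(4S/\delta)/n\}^{1/2}$. If $\eta>1/2$, return $f_1$.

**Step 1:** Set $\mathbf w_1=(1/S,\ldots,1/S)$ and $\tau_1=1$.

**Step 2:** For $i=1,\ldots,n$, let $m_i$, $Q_i$ and $\varphi_{i,s}$ correspond to $(\mathbf w_i,\tau_i)$. Simulate one point $Y_i$ from $m_i$, using fresh randomness, and put $L_i=Q_i(Y_i)/m_i(Y_i)$. With the observation $X_i$, update
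$$
w_{i+1,s}\ \propto\ w_{i,s}\,\frac{1+\eta\varphi_{i,s}(X_i)}{1+\eta L_i\varphi_{i,s}(Y_i)},
\qquad
\tau_{i+1}=\max\Big\{2\eta,\ \frac{\tau_i}{1-\eta(L_i-1)}\Big\}. \tag{2}
$$
We check in the Appendix that $\tau_i$ stays in $[2\eta,1]$.

**Step 3:** Return $\hat f_A=g/\int g$, where $g=n^{-1}\sum_{i=1}^nQ_i+\eta f_1$.

**Procedure B (Hellinger distance and power divergences).** Fix prior weights $\boldsymbol\pi\in\mathcal W$ and step sizes $\eta_s\in(0,1)$.

**Step 1:** Set $v_{1,s}=\pi_s$.

**Step 2:** For $i=1,\ldots,n$, take $w_{i,s}\propto\eta_sv_{i,s}$ and $m_i=m_{\mathbf w_i}$, and update
$$
v_{i+1,s}=v_{i,s}\Big\{1-\eta_s+\eta_s\frac{f_s(X_i)}{m_i(X_i)}\Big\}, \tag{3}
$$
with the convention $0/0=1$.

**Step 3:** Return $\hat f_B=n^{-1}\sum_{i=1}^nm_i$.

Several ingredients are borrowed. Bousquet, Kane and Moran (2019) reduced the total variation problem to finding a density that is no farther from each candidate than $P$ is, and they introduced dual test functions for this purpose. Bousquet et al. (2021) combined these with entropy-based weights. Updating on one sample at a time follows randomized methods for games (Grigoriadis and Khachiyan, 1995). The damped importance weight in (2) is in the spirit of Neu (2015), and averaging successive fits is the progressive mixture device (Yang, 2000; Catoni, 2004).

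Recursion (3) is also known. It is the predictive recursion of Newton (2002) with constant steps, and the Soft-Bayes rule of Orseau, Lattimore and Legg (2017). Multiple step sizes are handled as in Gaillard, Stoltz and van Erven (2014). Our contributions are Procedure A, the oracle inequalities for both procedures, and the lower bound for $D_\alpha$.

## III. Theoretical properties

### A. Optimality in total variation

**Assumption 1.** The observations $X_1,\ldots,X_n$ are independent with common distribution $P$, and the candidates are fixed.

**Assumption 2.** Evaluating a candidate at a point, drawing from a candidate, drawing a uniform random number, and performing an arithmetic operation or comparison each take unit time.

Assumption 1 places no restriction on $P$, which need not have a density. Assumption 2 is used only for statements about running time.

**Theorem 1.** *Under Assumption 1, with probability at least $1-\delta$,*
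$$
d_{TV}(P,\hat f_A)\le2\min_sd_{TV}(P,f_s)+26\sqrt{\frac{\log(4S/\delta)}{n}} .
$$
*Under Assumption 2, the pairs $(\mathbf w_i,\tau_i)$ that determine $\hat f_A$ are computed in $O(nS)$ time. Afterwards $g(x)$ can be evaluated in $O(nS)$ time, and an exact draw from $\hat f_A$ takes $O(nS)$ expected time.*

The proof is in the Appendix. A remainder $\varepsilon$ thus costs $O\{\log(S/\delta)/\varepsilon^2\}$ observations and $O\{S\log(S/\delta)/\varepsilon^2\}$ time. By the standard Assouad and two-point bounds, this many observations are needed in the worst case even when $P$ is one of the candidates. No constant below $2$ is attainable with a sample size independent of the sample space (Chan et al., 2014; Bousquet, Kane and Moran, 2019). The running time has the same order as evaluating every candidate at every observation.

### B. Optimality in Hellinger distance and power divergences

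**Assumption 3.** The step sizes satisfy $0<\eta_s\le(1-\alpha)^{1/\alpha}$.

For the Hellinger distance, this means $\eta_s\le1/4$. No bound on the densities or their ratios is required.

**Theorem 2.** *Under Assumptions 1 and 3, for every $\delta\in(0,1)$, with probability at least $1-\delta$,*
$$
D_\alpha(P,\hat f_B)\le\min_s\Big\{\frac{1-\alpha\eta_s}{\alpha(1-\eta_s)}\,D_\alpha(P,f_s)+\frac{1-\alpha}{\eta_sn}\log\frac1{\pi_s\delta}\Big\}.
$$
*The right-hand side with $\delta=1$ bounds $\mathbb E D_\alpha(P,\hat f_B)$.*

In particular, a uniform prior and a common step $\eta\le1/4$ give
$$
h^2(P,\hat f_B)\le\Big(2+\frac\eta{1-\eta}\Big)\min_sh^2(P,f_s)+\frac{\log(S/\delta)}{2\eta n}.
$$
The step can also be learned from the data.

**Corollary 1.** *Let $k_n=1+\lceil\log_4n\rceil$. Run Procedure B with a uniform prior on $k_n$ copies of each candidate, with steps $4^{-1},\ldots,4^{-k_n}$. Under Assumption 1, with probability at least $1-\delta$,*
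$$
h(P,\hat f_B)\le\sqrt2\,\min_sh(P,f_s)+\sqrt{\frac{2\log(Sk_n/\delta)}{n}} .
$$

The next result shows that these constants cannot be lowered. It covers all estimators, including randomized ones, with $\mu$ the Lebesgue measure on $\mathbb R$.

**Theorem 3.** *Fix $\alpha\in(0,1)$.*

*(a) For every $0\le c<1/\alpha$, there are a finite list of candidates and an $\varepsilon>0$ with the following property. For every $n$ and every estimator, some $P$ satisfies*
$$
\mathbb ED_\alpha(P,\hat f)\ge c\min_sD_\alpha(P,f_s)+\varepsilon .
$$

*(b) For every $0<\zeta\le(1-\alpha)/6$, there is a constant $C=C(\alpha,\zeta)$ with the following property. If $S\ge C$ and $n\ge C\log S$, there are $S$ candidates such that, for every estimator, some $P$ satisfies*
$$
\mathbb ED_\alpha(P,\hat f)\ge\frac{1+\zeta}\alpha\min_sD_\alpha(P,f_s)+\frac{(1-\alpha)^2\log S}{100\,\zeta n}.
$$

To compare the two theorems, suppose also that $\zeta\le(1-\alpha)^{1+1/\alpha}$. With a uniform prior and $\eta_s=\zeta/(1-\alpha+\zeta)$, Theorem 2 gives the constant $(1+\zeta)/\alpha$ and an expected remainder of at most $2(1-\alpha)^2\log S/(\zeta n)$. This matches part (b) up to an absolute factor.

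Hence $1/\alpha$ is the infimum of the attainable constants for $D_\alpha$, and $\sqrt2$ is the optimal constant for $h$. Letting $\zeta$ tend to zero in part (b) also shows that no estimator satisfies $\mathbb Eh^2\le2\min_sh^2+C\log S/n$ with an absolute $C$. This is why Corollary 1 is stated for the distance and not for its square.

## IV. Comparison with alternative methods

The table compares guarantees in total variation for a remainder $\varepsilon$. The notation $\tilde O$ hides polylogarithmic factors, and $\delta$ is fixed in the second and third rows.

| Method | Constant | Sample size | Time |
|---|---|---|---|
| Yatracos (1985) | 3 | $O\{\log(S/\delta)/\varepsilon^2\}$ | polynomial in $S$ and $n$ |
| Bousquet, Kane and Moran (2019) | 2 | $\tilde O(\sqrt S/\varepsilon^{5/2})$ | grows with the sample space |
| Bousquet et al. (2021) | 2 | $\tilde O(\log S/\varepsilon^2)$ | grows with the sample space |
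| Aliakbarpour, Bun and Smith (2024) | 3 | $O\{\log(S/\delta)/\varepsilon^2\}$ | $\tilde O\{S/(\delta^3\varepsilon^3)\}$ |
| Aamand et al. (2025) | 3 | $O\{\log(S/\delta)/\varepsilon^2\}$ | $\tilde O\{S/(\delta\varepsilon^2)\}$ |
| Procedure A | 2 | $O\{\log(S/\delta)/\varepsilon^2\}$ | $O\{S\log(S/\delta)/\varepsilon^2\}$ |

The computational models differ somewhat. The selection methods compare densities and use the probabilities that the candidates assign to the sets $\{f_s>f_{s'}\}$. Procedure A uses density values and draws. Its output is generally not a mixture of the candidates, so the barrier $3-2/S$ does not apply. For the Hellinger distance, by contrast, Theorems 2 and 3 show that a mixture is optimal among all estimators.

## V. Applications

The candidates may be fitted on a separate part of the sample, since the theorems then apply conditionally on that part. For kernel estimates with a nonnegative kernel and a finite grid of bandwidths, Theorem 1 replaces the constant $3$ of Devroye and Lugosi (2001) by $2$, with a remainder of the same order as in their finite-list bound.

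If a class $\mathcal F$ of densities has an $\varepsilon$-net of size $N$ in total variation, then running Procedure A on the net gives, with probability at least $1-\delta$,
$$
d_{TV}(P,\hat f_A)\le2\inf_{f\in\mathcal F}d_{TV}(P,f)+2\varepsilon+26\sqrt{\log(4N/\delta)/n}.
$$

Procedure B never uses $\mu$. It therefore applies to conditional densities $f_s(y\mid z)$ when the covariate distribution is unknown: take $\mu$ to be the product of that distribution and the reference measure for $y$. Theorem 2 and Corollary 1 then hold for the divergence averaged over the covariate.

## VI. Concluding remark

Averaging with weights learned from held-out observations attains the optimal oracle constant for both classical losses in density estimation.

Some points remain open. The tuning-free bound in Corollary 1 contains $\log k_n$, which is of order $\log\log n$. This term is absorbed when $S/\delta\ge k_n$, and we do not know whether it can always be removed. Procedure A is randomized and takes $\delta$ as an input. It provides exact draws and the density up to normalization, but it does not compute the normalizing constant. Finally, we have not treated classes that are controlled only by a Vapnik–Chervonenkis dimension and have no finite net.

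## Appendix

Let $\mathbb E_i$ denote expectation conditional on everything observed or simulated before step $i$. We repeatedly use the following fact. Suppose that $V_i>0$ is determined after step $i$, that $a_i$ is determined before step $i$, and that $\mathbb E_iV_i\le e^{a_i}$. Then $\prod_iV_ie^{-a_i}$ has mean at most one. By Markov's inequality, with probability at least $1-e^{-\ell}$,
$$
\sum_{i=1}^n\log V_i\le\sum_{i=1}^na_i+\ell. \tag{A.1}
$$
By Jensen's inequality, (A.1) also holds in expectation with $\ell=0$.

### Proof of Theorem 1

The bound is trivial if $\eta>1/2$, so assume $\eta\le1/2$. Put $\ell=\log(4/\delta)$, so that $n\eta^2=\log S+\ell\ge1$. Fix an index $s$ minimizing $d_{TV}(P,f_s)$, and define
$$
A_i=\int Q_i,\qquad \bar A=\frac1n\sum_iA_i,\qquad r_i=P\varphi_{i,s}-\int\varphi_{i,s}Q_i .
$$
By (1), $Q_i$ vanishes wherever $m_i$ does, and
$$
0\le\tau_iL_i\le1,\qquad\mathbb E_iL_i=A_i,\qquad\mathbb E_i\{L_i\varphi_{i,s}(Y_i)\}=\int\varphi_{i,s}Q_i. \tag{A.2}
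$$
The second relation in (1) gives
$$
\int(f_s-Q_i)_+=\int\varphi_{i,s}f_s-\int\varphi_{i,s}Q_i\le d_{TV}(P,f_s)+r_i. \tag{A.3}
$$
It therefore suffices to bound $\bar A$ and $\sum_ir_i$.

Write $\xi_i=\eta(L_i-1)$ and $\tilde\tau_i=\tau_i/(1-\xi_i)$. Suppose that $\tau_i\in[2\eta,1]$. Then $-\eta\le\xi_i\le1/2$, and
$$
1-\xi_i-\tau_i\ge1+\eta-\frac\eta{\tau_i}-\tau_i=\frac{(1-\tau_i)(\tau_i-\eta)}{\tau_i}\ge0 .
$$
Thus $\tilde\tau_i\le1$, and by induction every $\tau_i$ lies in $[2\eta,1]$. Since $\tilde\tau_i\ge2\eta/(1+\eta)\ge2\eta-2\eta^2$, we also have
$$
\tilde\tau_i\le\tau_{i+1}\le\tilde\tau_i+2\eta^2. \tag{A.4}
$$
We now apply (A.1) four times. The four conclusions hold together with probability at least $1-\delta$.

*The total mass.* Take $V_i=1-\xi_i=\tau_i/\tilde\tau_i$. Its conditional mean is $1-\eta(A_i-1)\le e^{-\eta(A_i-1)}$. By (A.4), $\prod_iV_i\ge\tau_1/\tau_{n+1}\ge1$. Hence $n\eta(\bar A-1)\le\ell$, and so
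$$
\bar A\le1+\eta\le3/2. \tag{A.5}
$$

*The levels.* Let $U_i=\tilde\tau_i-\tau_i=\tau_i\xi_i/(1-\xi_i)$. Then
$$
|U_i|\le2\tau_i|\xi_i|\le2\eta\le1,\qquad U_i\le\tau_i\xi_i+2\tau_i\xi_i^2 .
$$
By (A.2), $\tau_i\xi_i^2\le\eta^2\tau_i(L_i^2+1)\le\eta^2(L_i+1)$. Using $e^u\le1+u+u^2$ for $|u|\le1$, we obtain
$$
\mathbb E_ie^{U_i}\le1+\eta\tau_i(A_i-1)+6\eta^2(A_i+1).
$$
On the other hand, (A.4) gives $\sum_iU_i\ge-1-2n\eta^2$. Applying (A.1) to $V_i=e^{U_i}$ and using (A.5),
$$
\eta\sum_i\tau_i(1-A_i)\le1+\ell+2n\eta^2+6n\eta^2(\bar A+1)\le19n\eta^2. \tag{A.6}
$$

*The weights.* Let $Z_i$ be the normalizing constant in the weight update (2). For $x,y\ge0$ we have $(1+x)/(1+y)\le1+x-y+y^2$. Together with (1), (A.2) and $\varphi_{i,j}^2\le\varphi_{i,j}$, this gives
$$
Z_i=\sum_jw_{i,j}\frac{1+\eta\varphi_{i,j}(X_i)}{1+\eta L_i\varphi_{i,j}(Y_i)}
\le1+\eta\tau_i(1-L_i)+\eta^2L_i .
$$
Consequently,
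$$
\mathbb E_iZ_i\le\exp\{\eta\tau_i(1-A_i)+\eta^2A_i\}.
$$
Next let
$$
R_i=\frac{1+\eta L_i\varphi_{i,s}(Y_i)}{1+\eta\varphi_{i,s}(X_i)}.
$$
The points $X_i$ and $Y_i$ are conditionally independent, so
$$
\mathbb E_iR_i\le\Big(1+\eta\int\varphi_{i,s}Q_i\Big)\big(1-\eta P\varphi_{i,s}+\eta^2\big)\le\exp(-\eta r_i+\eta^2).
$$
Since $Z_iR_i=w_{i,s}/w_{i+1,s}$, we have $\prod_iZ_iR_i\ge1/S$. Apply (A.1) to $Z_i$ and to $R_i$, and add the results. With (A.5) and (A.6), this yields
$$
\eta\sum_ir_i\le\log S+2\ell+\eta\sum_i\tau_i(1-A_i)+n\eta^2(\bar A+1)\le24n\eta^2. \tag{A.7}
$$

*The final average.* By convexity, (A.3) and (A.7),
$$
\int(f_s-g)_+\le d_{TV}(P,f_s)+24\eta .
$$
By (A.5), $\int g\le1+2\eta$, and hence $\int(g-\hat f_A)_+=(\int g-1)_+\le2\eta$. Therefore
$$
d_{TV}(f_s,\hat f_A)=\int(f_s-\hat f_A)_+\le d_{TV}(P,f_s)+26\eta .
$$
The triangle inequality gives the stated bound.

*Running time.* Each step uses one draw from a mixture, $2S$ density evaluations, two weighted quantiles and $O(S)$ further operations. A weighted quantile takes $O(S)$ time: find the unweighted median by linear-time selection (Blum et al., 1973) and recurse on the appropriate half. This proves the bounds for fitting and for evaluating $g$.

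To draw from $\hat f_A$, repeat the following until a point is accepted. With probability $1/2$, choose $i$ uniformly, draw $Y$ from $m_i$, and accept it with probability $2\eta Q_i(Y)/m_i(Y)$, which is at most $2\eta/\tau_i\le1$. Otherwise draw $Y$ from $f_1$ and accept it with probability $2\eta^2$. In one round, the accepted point has sub-probability density $\eta g$. The output therefore has density $\hat f_A$, and the expected number of rounds is $(\eta\int g)^{-1}\le\eta^{-2}\le n$. Each round takes $O(S)$ time. ∎

### Proof of Theorem 2

Fix an index $s$ attaining the minimum in the statement. This index is not random. Write $f=f_s$ and $\eta=\eta_s$, and put
$$
a=\frac{1-\alpha\eta}{1-\alpha},\qquad b=a-1=\frac{\alpha(1-\eta)}{1-\alpha}.
$$
The leading constant in the theorem is $a/b$.

We first prove that
$$
\frac{y}{(1-\eta+\eta y)^\alpha}\ge ay^{1-\alpha}-b\qquad\text{for all }y\ge0. \tag{A.8}
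$$
Regard the left-hand side as a function $\psi$ of $z=y^{1-\alpha}$. Let $u=\eta y/(1-\eta+\eta y)$, which increases from $0$ to $1$ with $z$ and equals $\eta$ at $z=1$. Differentiation gives
$$
\psi'(z)=\frac{(u/\eta)^\alpha(1-\alpha u)}{1-\alpha}.
$$
As a function of $u$, this increases on $[0,1/(1+\alpha)]$ and decreases afterwards. At $u=\eta$ it equals $a$, and Assumption 3 implies $\eta\le1/e<1/(1+\alpha)$. At $u=1$ it equals $\eta^{-\alpha}\ge1/(1-\alpha)\ge a$, again by Assumption 3. Thus $\psi'\le a$ on $(0,1)$ and $\psi'\ge a$ on $(1,\infty)$. Since $\psi(1)=1$, we get $\psi(z)\ge1+a(z-1)$, which is (A.8).

Now fix $i$, and write $m=m_i$ and $\tilde m=(1-\eta)m+\eta f$. All weights are positive, so $f$ vanishes wherever $m$ does. On $\{m>0\}$, the weighted arithmetic–geometric mean inequality and (A.8) with $y=f/m$ give
$$
\alpha\,\frac{pf}{\tilde m}+(1-\alpha)f\ \ge\ \frac{p^\alpha f}{\tilde m^\alpha}\ \ge\ a\,p^\alpha f^{1-\alpha}-b\,p^\alpha m^{1-\alpha}.
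$$
We integrate over $\{m>0\}$. The singular part of $P$ and the set $\{m=0\}$ contribute nonnegative amounts to $P(f/\tilde m)$. Using $a-b=1$, we obtain
$$
\alpha\{P(f/\tilde m)-1\}\ge bD_\alpha(P,m)-aD_\alpha(P,f).
$$
The identity $(1-\eta)m/\tilde m+\eta f/\tilde m=1$ holds everywhere under the convention $0/0=1$. It follows that
$$
P(m/\tilde m)\le1-\frac\eta{1-\alpha}\Big\{D_\alpha(P,m)-\frac abD_\alpha(P,f)\Big\}. \tag{A.9}
$$

By the choice of $\mathbf w_i$,
$$
\sum_jv_{i,j}\eta_j\Big\{\frac{f_j(X_i)}{m_i(X_i)}-1\Big\}=0,
$$
so (3) preserves $\sum_jv_{i,j}=1$. Let $V_i=v_{i,s}/v_{i+1,s}=m(X_i)/\tilde m(X_i)$. Then $\prod_iV_i\ge\pi_s$, and $\mathbb E_iV_i$ is the left-hand side of (A.9). By (A.1), with probability at least $1-\delta$,
$$
\frac\eta{1-\alpha}\sum_{i=1}^n\Big\{D_\alpha(P,m_i)-\frac abD_\alpha(P,f)\Big\}\le\log\frac1{\pi_s\delta}.
$$
Convexity gives $D_\alpha(P,\hat f_B)\le n^{-1}\sum_iD_\alpha(P,m_i)$, which proves the first claim. The expectation form of (A.1) proves the second. ∎

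### Proof of Corollary 1

Let $h_*=\min_sh(P,f_s)\le1$ and $B=\log(Sk_n/\delta)/n$. Let $\eta$ be the largest step in the grid that does not exceed $\sqrt B/h_*$, with $\eta=1/4$ if $h_*=0$. Such a step exists because $\sqrt B\ge1/(4n)\ge4^{-k_n}$. Then $\eta h_*^2\le h_*\sqrt B$ and $1/\eta\le4+4h_*/\sqrt B$. Theorem 2 with $\alpha=1/2$ gives
$$
h^2(P,\hat f_B)\le2h_*^2+\tfrac43\eta h_*^2+\frac B{2\eta}\le2h_*^2+\tfrac{10}3h_*\sqrt B+2B\le2\big(h_*+\sqrt B\big)^2 .\qquad∎
$$

### Proof of Theorem 3

We hide part of the mass on a fine random set, a device used for total variation by Chan et al. (2014) and by Bousquet, Kane and Moran (2019).

*Construction.* Fix integers $d\ge1$ and $k\ge2$, and numbers $\kappa\in(0,1]$ and $\gamma\in[0,1/2]$. Put
$$
\theta=\frac{1-\gamma}k,\qquad u=\frac{\kappa(1-\theta)}{d(k-1)}\ge\frac\kappa{dk}.
$$
Take disjoint unit intervals $I_0$ and $I_{b,l}$, for $b\le d$ and $l\le k$. For $J\in\{1,\ldots,k\}^d$, let $\bar P_J$ be uniform within each interval. It gives mass $1-\kappa$ to $I_0$, mass $\kappa\theta/d$ to each $I_{b,J_b}$, and mass $u$ to every other $I_{b,l}$. Write $I_J=\bigcup_bI_{b,J_b}$. The candidate $f_J$ is the density of $\bar P_J$ conditioned on the complement of $I_J$.

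Divide each interval into $N$ equal blocks, and each block into $N$ equal cells. Let $T$ select one cell from each block, uniformly and independently. Define $P_{J,T}$ from $\bar P_J$ by spreading the mass of each block in $I_J$ uniformly over its selected cell. Since $\kappa\theta\le1/k$,
$$
D_\alpha(P_{J,T},f_J)=1-(1-\kappa\theta)^\alpha\le\frac{\alpha\kappa\theta}{1-\kappa\theta}\le\frac{\alpha\kappa(1-\gamma)}{k-1}. \tag{A.10}
$$
We draw $J$ uniformly and independently of $T$, sample from $P_{J,T}$, and bound the average risk from below. The terms $o(1)$ below refer to $N\to\infty$ and are uniform over estimators.

*The hidden part.* The blocks of $I_J$ that contain an observation have total $P_{J,T}$-mass at most $n/N$. Given $J$, the sample and the estimator's randomness, the selected cells of the other blocks are still uniform. Their total $\hat f$-mass thus has mean at most $1/N$. By the inequalities of Hölder and Jensen,
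$$
\mathbb E\int_{I_J}p_{J,T}^\alpha\hat f^{1-\alpha}\le(n/N)^\alpha+N^{-(1-\alpha)}=o(1).
$$

When no two observations share a block of $I_J$, the likelihood averaged over $T$ equals the likelihood under $\bar P_J$. Under either model, two observations share such a block with probability at most $n^2/N$. The integral over the complement of $I_J$ lies in $[0,1]$ and is a function of $J$ and $\hat f$ alone. At a cost of $o(1)$, we may therefore compute its mean with the sample drawn from $\bar P_J$.

*The visible part.* In the latter model, let $\omega_{b,l}$ be the posterior probability that $J_b=l$. The posterior mean of $\int_{I_J^c}\bar p_J^\alpha\hat f^{1-\alpha}$ is
$$
(1-\kappa)^\alpha\int_{I_0}\hat f^{1-\alpha}+\sum_{b,l}(1-\omega_{b,l})u^\alpha\int_{I_{b,l}}\hat f^{1-\alpha}.
$$
By Hölder's inequality, this is at most
$$
\Big\{1-\kappa+u\sum_{b,l}(1-\omega_{b,l})^{1/\alpha}\Big\}^\alpha .
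$$
Let $\beta=\mathbb E\sum_l\omega_{b,l}^2$, which by symmetry does not depend on $b$. We use
$$
x^\alpha\le1+\alpha(x-1),\qquad(1-\omega)^{1/\alpha}\le1-\frac\omega\alpha+\frac{\omega^2}{2\alpha^2},\qquad\kappa-du(k-1)=\kappa\theta .
$$
If $\beta\le2\alpha(1-\alpha)$, these relations and $du\ge\kappa/k$ give
$$
\mathbb ED_\alpha(P_{J,T},\hat f)\ge\alpha\kappa\theta+du\Big(1-\alpha-\frac\beta{2\alpha}\Big)-o(1)
\ge\frac\kappa k\Big(1-\alpha\gamma-\frac\beta{2\alpha}\Big)-o(1). \tag{A.11}
$$

*The posterior.* We have $\beta\le\mathbb E\max_l\omega_{b,l}$, which is the best probability of guessing $J_b$. Revealing the other coordinates of $J$ can only increase this probability, so fix them. Let $R$ be obtained from $\bar P_J$ by giving each of $I_{b,1},\ldots,I_{b,k}$ mass $\kappa/(dk)$. Direct computation gives
$$
\chi^2(\bar P_J,R)=\frac{\kappa\gamma^2}{d(k-1)} .
$$
Let $\Lambda_l$ be the likelihood ratio of the sample under $J_b=l$ with respect to $R^{\otimes n}$. The best guessing probability is
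$$
\frac1k\mathbb E_R\max_l\Lambda_l\le\frac1k\Big(\sum_l\mathbb E_R\Lambda_l^2\Big)^{1/2}\le k^{-1/2}\exp\Big\{\frac{n\kappa\gamma^2}{2d(k-1)}\Big\}.
$$
Hence
$$
\beta\le k^{-1/4}\qquad\text{whenever}\qquad2n\kappa\gamma^2\le d(k-1)\log k. \tag{A.12}
$$

*Part (a).* Take $d=1$, $\kappa=1$ and $\gamma=0$, so that (A.12) holds for every $n$. For large $k$, (A.10) and (A.11) show that the average excess risk over $c\min_sD_\alpha$ is at least
$$
\frac1k\Big(1-\frac{k^{-1/4}}{2\alpha}\Big)-\frac{c\alpha}{k-1}-o(1).
$$
Since $c\alpha<1$, we can fix $k$ so that the first two terms have a positive sum $2\varepsilon$. Given $n$, take $N$ large. The candidates do not depend on $N$, and some $P_{J,T}$ has excess risk at least $\varepsilon$.

*Part (b).* Take $\gamma=3\zeta/(1-\alpha)$, and fix $k$ such that
$$
\frac{k^{-1/4}}{2\alpha}+\frac4k\le\zeta .
$$
This also ensures $k^{-1/4}\le2\alpha(1-\alpha)$. Suppose that $S\ge k$ and $n\ge k\gamma^{-2}\log S$, and set
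$$
d=\Big\lfloor\frac{\log S}{\log k}\Big\rfloor,\qquad\kappa=\frac{d(k-1)\log k}{2n\gamma^2}\le1 .
$$
There are $k^d\le S$ candidates, and we repeat one of them to obtain exactly $S$. By (A.10),
$$
\frac{1+\zeta}\alpha\min_sD_\alpha(P_{J,T},f_s)\le\frac\kappa k\Big(1+\zeta-\gamma+\frac4k\Big).
$$
Subtract this from (A.11), and use (A.12) and $d\log k\ge\frac12\log S$. Up to $o(1)$, the average excess risk is at least
$$
\frac\kappa k\{(1-\alpha)\gamma-2\zeta\}=\frac{\kappa\zeta}k\ge\frac{\zeta\log S}{8n\gamma^2}=\frac{(1-\alpha)^2\log S}{72\,\zeta n}.
$$
For $N$ large, some $P_{J,T}$ therefore satisfies the stated bound. ∎
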